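\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\pr}{\operatorname{pr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Exact Lagrangian tori and invariant rulings of finite type cluster surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cluster surface of type $A_2$ contains exactly five exact Lagrangian tori up to Hamiltonian isotopy. The surfaces of types $B_2$ and $G_2$ carry a cyclic symmetry, and we show that they contain exactly six and eight invariant exact tori up to equivariant Hamiltonian isotopy. The proofs rely on invariant rulings by pseudoholomorphic spheres. We give applications to Lagrangian fillings of the trefoil and to compactly supported symplectomorphisms.
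\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This article classifies exact Lagrangian tori in three affine surfaces, two of which come with a symmetry. Recall that a closed Lagrangian submanifold $L$ of $(W,d\lambda)$ is \emph{exact} if $\lambda|_L$ is exact. When a finite group acts preserving $\lambda$, we call two invariant exact Lagrangians \emph{isotopic} if a smooth path of invariant exact Lagrangians joins them. Such a path is generated by a compactly supported Hamiltonian isotopy commuting with the group. The nearby Lagrangian conjecture asks whether a cotangent bundle contains a single isotopy class. We consider the corresponding question for surfaces that contain several copies of $(\C^*)^2\cong T^*T^2$.

Fix $b\in\{1,2,3\}$. Put $b_j=b$ for odd $j$ and $b_j=1$ for even $j$. The recursion
\begin{equation}\label{rec}
x_{j-1}x_{j+1}=1+x_j^{b_j}
\end{equation}
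is periodic, with period $n=5,6,8$ respectively \cite{FZ}, and we read indices modulo $n$. All the $x_j$ are regular functions on the smooth affine surface
\[
U=U_b=\{x_0x_2=1+x_1^{b},\quad x_1x_3=1+x_2\}\subset\C^4,
\]
the \emph{cluster surface} of type $A_2$, $B_2$ or $G_2$. The group $G$ of $b$-th roots of unity acts on $U$ by $(x_0,\zeta x_1,x_2,\zeta^{-1}x_3)$. We write $\widehat U_b$ for the complete Liouville manifold associated with $U$, see Subsection \ref{forms}.

\begin{example}
For each $j$ the functions $x_j,x_{j+1}$ are coordinates on an open subset $(\C^*)^2\subset U$. For a suitable K\"ahler form, a torus on which $|x_j|$ and $|x_{j+1}|$ are small constants is exact. This gives $n$ classes of invariant exact tori, the \emph{cluster tori}. We construct them in Section \ref{last}.
\end{example}

\begin{theorem}\label{A}
The manifold $\widehat U_1$ contains exactly five exact Lagrangian tori up to Hamiltonian isotopy, namely the cluster tori.
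\end{theorem}

\begin{theorem}\label{B}
Up to equivariant Hamiltonian isotopy, $\widehat U_2$ contains exactly six and $\widehat U_3$ exactly eight $G$-invariant exact Lagrangian tori, namely the cluster tori.
\end{theorem}

Exact tori indexed by clusters have been constructed and distinguished by Shende, Treumann and Williams \cite{STW}; see also \cite{PT,HK}. What is new here is that there are no others. Casals \cite[Section 5]{Cas} conjectured that the exact fillings of Legendrian links of finite type are counted by clusters, and that symmetric fillings account for the types $B$, $C$, $F$ and $G$. Our theorems establish the counterpart of this prediction for closed Lagrangians in the types $A_2$, $B_2$ and $G_2$.

In dimension four the nearby Lagrangian conjecture holds for the sphere and the projective plane \cite{Hi,HPW}, for the torus \cite{DGI}, for the Klein bottle \cite{GWY}, and in a version for pinwheels \cite{ABH}. The closest earlier result is Dimitroglou Rizell's classification of tori in the complement of a smooth conic in $\C^2$ \cite{DR}. Its analogue for fillings is Thomson's theorem on the Hopf link \cite{Th}. Both concern two charts related by one mutation. To our knowledge, no classification was known in the presence of non-commuting mutations.

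Our starting point is an idea from Kim's work on invariant global surfaces of section \cite{Kim}. When automatic transversality holds and a linking condition prevents breaking, a family of curves that exists for one almost complex structure exists for all of them. One may then choose a non-generic structure that respects a symmetry, and uniqueness makes the family invariant. We apply this to the curves $C_j=\{x_j=0\}$ and to the level sets of the $x_j$. Given an invariant exact torus $L$, we choose an invariant structure $J$ that is \emph{adapted} to $L$ in the sense of Subsection \ref{near}, and obtain $J$-holomorphic deformations $C_j(J)$ of the $C_j$.

\begin{theorem}\label{C}
Let $L$ be an invariant exact torus and let $J$ be adapted to $L$. Then $L$ misses all the curves $C_j(J)$. Linking with them defines non-zero classes $w_j\in H^1(L;\Z)$ with
\[
w_{j-1}+w_{j+1}=m_jw_j,\qquad m_j\in\{0,b_j\}.
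\]
The sequence $(m_j)$ depends only on the isotopy class of $L$, and two consecutive entries of it vanish.
\end{theorem}

We call $(m_j)$ the \emph{type} of $L$.

\begin{theorem}\label{D}
For every $j$ there is exactly one isotopy class of invariant exact tori with $m_j=m_{j+1}=0$. It has $m_i=b_i$ for all other $i$.
\end{theorem}

Theorems \ref{A} and \ref{B} follow at once from these two statements. The use of rulings to study Lagrangian surfaces goes back to Gromov \cite{Gr}, Hind \cite{Hi}, and Dimitroglou Rizell, Goodman and Ivrii \cite{DGI}. In place of their splitting construction, which appears in \cite{Hi,DGI}, we use an elementary estimate in a tube domain. To prove Theorem \ref{D} we inflate along fibers, as in \cite{LM}. The inflated fibers form a barrier that a Moser flow cannot cross, and this flow carries $L$ into a toric region where \cite{DGI} applies.

\medskip\noindent
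{\bf Further discussion.} We do not prove Casals's conjecture for fillings, see Subsection \ref{tref}. For $b=2,3$ we do not classify the tori that are not invariant. The following question also remains open.
\begin{quote}
\emph{Is every exact torus in a cluster surface of infinite type a cluster torus?}
\end{quote}
Our way of finding two consecutive zeros depends on the periodicity of \eqref{rec}.

\section{Applications}

\subsection{Fillings of the trefoil}\label{tref}
Let $\Lambda_0\subset S^3$ be the right-handed Legendrian trefoil with $tb=1$. Ekholm, Honda and K\'alm\'an \cite{EHK} found five distinct exact fillings of $\Lambda_0$. Attaching a Weinstein handle to the four-ball along $\Lambda_0$ gives the surface $\{xyz+x+z+1=0\}$, see \cite{CM,Cas}. This surface is $U_1$, with $(x,y,z)=(x_3,-x_1,x_4)$. An orientable exact filling is a punctured torus, and the core of the handle closes it up to an exact torus. Theorem \ref{A} therefore gives the following.

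\begin{corollary}
After they are capped by the core, the orientable exact fillings of $\Lambda_0$ fall into at most five Hamiltonian isotopy classes in $\widehat U_1$.
\end{corollary}

\noindent The conjecture of \cite{Cas} asks for isotopies inside the ball. Ours may cross the cocore of the handle.

\subsection{Compactly supported symplectomorphisms}
\begin{corollary}
A compactly supported symplectomorphism $\Phi$ of $\widehat U_1$ maps every exact torus $L$ to a torus Hamiltonian isotopic to $L$.
\end{corollary}
\begin{proof}
We use the compactification $Y=U\cup D$ of Section \ref{prelim}. Applying the Liouville flow, we may assume that $L$ and the support of $\Phi$ lie in $U$. Extend $\Phi$ to $Y$ by the identity. For $b=1$ the components of $D$ span $H_2(Y;\mathbb Q)$, so $\Phi$ acts trivially on homology. If $J$ is adapted to $L$, then $\Phi_*J$ is adapted to $\Phi(L)$ and $C_j(\Phi_*J)=\Phi(C_j(J))$. The two tori thus have the same type, and Theorems \ref{C} and \ref{D} apply.
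\end{proof}

\section{Preliminaries}\label{prelim}

\subsection{The compactification}
Put $\rho_1=(1,0)$, $\rho_2=(0,1)$, $\rho_3=(-1,0)$, and $\rho_{j+1}=b_{j+1}\rho_j-\rho_{j-1}$ for $3\le j<n$. Then $\rho_n=(0,-1)$. These vectors define a smooth toric surface, which is an iterated blow-up of $\PP^1\times\PP^1$, with coordinates $x_1,x_2$, over $(\infty,\infty)$. Let $(Y,J_0)$ be its blow-up at the point $(0,-1)$ and at the points $(\zeta,0)$ with $1+\zeta^b=0$.

The strict transform $D=D_1\cup\dots\cup D_n$ of the toric boundary is an anticanonical cycle of spheres, and $Y\setminus D=U$. We call the points $D_j\cap D_{j+1}$ the \emph{nodes}. From now on $C_j$ denotes the closure in $Y$ of $\{x_j=0\}\subset U$. The last blow-ups created $C_1\cup C_2$. Contracting $C_2\cup C_3$ instead is an elementary transformation of the ruling $x_2$, and it gives the same description with all indices raised by one. Hence the following holds for every $j$.
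\begin{enumerate}
\item[(Y1)] The function $x_j$ extends to a ruling $Y\to\PP^1$ with fiber class $F_j$. The curves $D_{j\pm1}$ are sections, and $F_j\cdot F_{j+1}=1$.
\item[(Y2)] The curve $C_j$ is a disjoint union of $b_{j+1}$ exceptional spheres. Each meets $D$ once and transversally, at a point of $D_j$.
\item[(Y3)] The reducible fibers of $x_j$ are as follows. The \emph{polar fiber} $x_j^{-1}(\infty)$ is supported on $D_{j+2}\cup\dots\cup D_{j-2}$. The zero fiber is $D_j+C_j$. The fiber over a root of $1+x^{b_j}$ is the sum of one component of $C_{j-1}$ and one of $C_{j+1}$.
\end{enumerate}
The action of $G$ extends to $Y$ and preserves each $D_j$. It multiplies $x_j$ by a character and permutes the roots of $1+x^{b_j}$ transitively.

The meridians of $C_1$ and $C_2$ generate the fundamental group of the open subset $(\C^*)^2\subset U$. So $U$ is simply connected, and exactness of a Lagrangian in $U$ does not depend on the choice of primitive.

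\subsection{Symplectic forms}\label{forms}
We call a $G$-invariant K\"ahler form on $Y$ \emph{admissible} if it is exact on $U$. The map $(x_1,\dots,x_n)\colon Y\to(\PP^1)^n$ is finite. Therefore the sum $\sum\nu_jD_j$ of the polar fibers is ample, and all $\nu_j>0$. It gives an admissible form $\omega$ with $\omega=dd^c\varphi$ on $U$, where $\varphi$ is $G$-invariant, exhausting, and has logarithmic poles along $D$. We normalize so that the integral of $\lambda=d^c\varphi$ over a shrinking meridian of $D_j$ tends to $-\nu_j$.

Near a node, $\omega$ has an invariant potential that is at least $\kappa(|x_j|^2+|x_{j+1}|^2)$ and vanishes at the node. Replace it by its regularized maximum with $\frac\kappa2(|x_j|^2+|x_{j+1}|^2)+\delta$, for small $\delta>0$. We may thus fix $r\in(0,1)$ such that, for every $j$, the form $\omega$ is a multiple of the Euclidean form on the bidisc
\[
\Omega_j=\{|x_j|\le r,\ |x_{j+1}|\le r\}\subset Y .
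\]
By (Y3) we may also assume that $|x_i|>1$ on $\Omega_j$ for $i\ne j,j+1$.

The Liouville field of $\lambda$ is the gradient of $\varphi$, and it has no zeros near $D$. We define $\widehat U_b$ as the completion of $\{\varphi\le c\}$ for large $c$. This is the usual Liouville manifold of an affine variety \cite[Section 4b]{Se}. The backward Liouville flow moves compact families of exact tori into $\{\varphi<c\}$, so it suffices to work in $(U,\omega)$.

\begin{lemma}\label{tangent}
Let $\omega'$ be an invariant symplectic form on $Y$ for which the $D_j$ are symplectic. Let $\alpha$ be an invariant one-form vanishing near the nodes. Then there is an invariant function $h$, vanishing near the nodes, such that the vector field $W$ defined by $\iota_W\omega'=\alpha+dh$ is tangent to $D$. The function can be chosen smoothly in compact families. Moreover $|dh|\le C\sup|\alpha|+1$, where $C$ depends only on a lower bound for the angle between $TD$ and its $\omega'$-complement.
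\end{lemma}
\begin{proof}
Along $D$ and away from the nodes, let $\eta$ be the covector field that vanishes on $TD$ and equals $-\alpha$ on the complement. It defines a fiberwise linear function on a fixed tubular neighborhood. Cut this function off at distance $\delta$ from $D$ and average over $G$ to obtain $h$. Then $\alpha+dh$ vanishes on the complement of $TD$, so $W$ is tangent to $D$. Finally, $|dh|\le C'\sup|\eta|+O(\delta)$.
\end{proof}

\subsection{Tubes}
Let $\omega'$ be admissible and let $L\subset(U,\omega')$ be an invariant exact torus. Choose an invariant flat metric of area one on $L$, and write $L=\R^2/\Lambda$. A \emph{tube of width $\varepsilon$} is an equivariant symplectic embedding of $\{(q,p)\in T^*L:|p|\le\varepsilon\}$ into $U$ extending the inclusion of $L$. For $N>0$ let $J^N$ be the complex structure on the tube with holomorphic coordinate
\[
u=y+iq\in\C^2/i\Lambda,\qquad y=Np .
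\]
It is invariant and compatible with $\omega'=\frac1N\,dy\wedge dq$. The tube becomes $\{|y|\le N\varepsilon\}$.

Along any smooth path of pairs $(\omega',L)$ there is a smooth family of tubes, which after a decrease of $\varepsilon$ agrees with prescribed tubes at the ends. Indeed, invariant metrics form a convex set, and uniformization makes them flat. The equivariant Weinstein theorem holds with parameters. Two germs of Weinstein charts are joined by conjugating their difference with fiberwise scaling.

Let $\mathcal J(\omega')$ be the space of $G$-invariant $\omega'$-compatible almost complex structures that equal $J_0$ near $D$. By the usual retraction from invariant metrics, it is connected. Invariant compatible structures prescribed on a tube extend to elements of it, also in families.

We use the following theorem of Dimitroglou Rizell, Goodman and Ivrii.

\begin{theorem}[{\cite[Theorem B]{DGI}}]\label{DGI}
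Every closed exact Lagrangian submanifold of $T^*T^2$ is Hamiltonian isotopic to the zero section.
\end{theorem}

\section{Pseudoholomorphic spheres}

We use positivity of intersections, the adjunction formula and Gromov compactness, see \cite{MS}. We also use automatic transversality \cite{Gr,HLS}: an embedded $J$-sphere of square at least $-1$ is regular for every $J$, and if its square is zero, the nearby spheres foliate a neighborhood of it.

\subsection{Invariant rulings}
\begin{proposition}\label{ruling}
Let $\omega'$ be admissible and let $J\in\mathcal J(\omega')$.
\begin{enumerate}
\item[(a)] Each component of $C_j$ is homologous to a unique $J$-sphere. This sphere is embedded and depends smoothly on $J$. Let $C_j(J)$ be the union of these spheres.
\item[(b)] Replace each $C_i$ by $C_i(J)$ in the reducible fibers of $x_j$. The complement of the resulting curves is foliated by embedded $J$-spheres of class $F_j$.
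\end{enumerate}
\end{proposition}
\begin{proof}
The fibers of $x_j$ near the polar fiber are $J$-holomorphic. So every $J$-curve has non-negative intersection with $F_j$. An irreducible $J$-curve with zero intersection is a component of every $J$-holomorphic divisor of class $F_j$ that it meets. Since $\omega'$ is exact on $U$, every $J$-curve meets $D$.

(a) Let $C$ be a component of $C_j$, and consider a stable $J$-curve of class $[C]$. As $C\cdot F_j=C\cdot F_{j+1}=0$, each of its components has zero intersection with $F_j$ and $F_{j+1}$. By (Y1), none of them covers $D_{j-1}$, $D_j$ or $D_{j+1}$. If one covered another $D_i$, the whole connected curve would lie in the polar fiber of $x_j$. This contradicts $C\cdot D_j=1$. Hence each component has positive intersection with $D$. Since $C\cdot D=1$, the curve is a simple sphere.

This sphere is embedded by adjunction, unique because $C^2=-1$, and regular. Along a path in $\mathcal J(\omega')$ the moduli space is therefore compact and projects to the parameter interval by a local diffeomorphism. It is non-empty for $J_0$, which proves (a).

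(b) Let $Y'$ be the complement in question. It is connected. The set of its points lying on an embedded $J$-sphere of class $F_j$ is non-empty, and it is open by automatic transversality. To see that it is closed, consider a stable curve of class $F_j$ through a point of $Y'$. It is connected and its components have zero intersection with $F_j$, so it misses the reducible fibers. The components of those fibers span $F_j^\perp$ over $\mathbb Q$. Thus each component of the stable curve represents a multiple of the primitive class $F_j$. The curve is then a simple sphere, and it is embedded. Distinct such spheres are disjoint.
\end{proof}

We call all the curves in (b), reducible or not, \emph{$J$-fibers}. Each meets the section $D_{j+1}$ in one point. Taking the value of $x_j$ at this point defines
\[
\pr_j\colon Y\to\PP^1 .
\]
By compactness and regularity, $\pr_j$ is continuous, also in $J$. Away from the reducible fibers it is a submersion depending smoothly on $J$. The pullback of a positive area form is positive on $J$-complex lines transverse to the fibers. Near the polar fiber, $\pr_j=x_j$.

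The reducible fibers lie over $0$, over $\infty$, and over a set $Z_j(J)\subset\C^*$ of $b_j$ points. Since $J$ is invariant, uniqueness shows that $G$ permutes the $J$-fibers. Hence $\pr_j$ transforms under $G$ as $x_j$ does, and $Z_j(J)$ is a single orbit.

\subsection{Spheres near an exact torus}\label{near}
\begin{proposition}\label{tube}
For all $a,\varepsilon>0$ there is $N_0$ with the following property. Let $\omega'$ be admissible with $\omega'(F_j)\le a$ for all $j$. Suppose that $J\in\mathcal J(\omega')$ equals $J^N$ on a tube of width $\varepsilon$ around an exact torus $L$, where $N\ge N_0$. Then:
\begin{enumerate}
\item[(a)] The curves $C_j(J)$ miss the inner tube $\{|y|\le N\varepsilon/2\}$.
\item[(b)] Let $\Sigma$ be a $J$-fiber through a point $P\in L$. There are $v\in\Lambda$ and a holomorphic embedding $\gamma$ of $\{z\in\C/i\Z:|\Re z|\le2\}$ into $\Sigma$ such that
\[
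0<|v|\le a/\varepsilon,\qquad |\gamma(z)-P-vz|\le\varepsilon/(4a).
\]
The image of $\gamma$ lies in the inner tube and is essential in the cylinder $\Sigma\setminus D$.
\end{enumerate}
\end{proposition}
\noindent In this situation we say that $J$ is \emph{adapted} to $L$.

\begin{proof}
Let $\Sigma$ be a component of some $C_j(J)$ or an irreducible $J$-fiber. Then $\Sigma^\circ=\Sigma\setminus D$ is a plane or a cylinder. The part of $\Sigma$ in the tube has Euclidean area at most $aN$. For a regular value $\tau<N\varepsilon$ of $|y|$ on $\Sigma$, let $\Sigma_\tau$ be the part where $|y|\le\tau$.

\emph{Step 1.} The closure of $\Sigma^\circ\setminus\Sigma_\tau$ has no compact component $S$. Otherwise, exactness of $L$ would give
\[
0<\int_S\omega'=\frac1N\int_{\partial S}y\cdot dq=-\frac1{2N}\int_{\partial S}d|y|^2\circ J .
\]
But $J$ turns a positive tangent vector of $\partial S$ into $S$, where $|y|$ increases, so the right-hand side is negative.

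Consequently, a boundary circle of a component of $\Sigma_\tau$ can bound a disc in $\Sigma^\circ$ only on the side of that component. Every component of $\Sigma_\tau$ is thus a disc or an essential annulus.

\emph{Step 2.} Suppose that a component of $\Sigma_\tau$ lifts to $\C^2$. Then it has no point with $|y|\le\tau-\sqrt{aN}$. Indeed, by Lelong's monotonicity inequality its area in the ball of radius $\sqrt{aN}$ around such a point would be at least $\pi aN$. If $\Sigma^\circ$ is a plane, all components are discs, and (a) follows for large $N$.

\emph{Step 3.} By (a), the fiber in (b) is irreducible. Choose regular values $\tau_1\in(\sqrt{aN},\sqrt{aN}+1)$ and $\tau_2\in(N\varepsilon-1,N\varepsilon)$. Let $A_1\subset A_2$ be the components of $\Sigma_{\tau_1}$ and $\Sigma_{\tau_2}$ through $P$. By Steps 1 and 2 they are essential annuli, and their core represents a non-zero class $v\in\Lambda$. Parametrize the interior of $A_2$ conformally by $\{\alpha<\Re z<\beta\}\subset\C/i\Z$, with $P$ at $z=0$. The parametrization has the form $\gamma(z)=P+vz+g(z)$, where $g$ is $\C^2$-valued and $g(0)=0$. The area bound reads
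\begin{equation}\label{energy}
|v|^2(\beta-\alpha)+\int|g'|^2\le aN .
\end{equation}

On each of the two annuli forming $A_2\setminus A_1$, the function $(|y|-\tau_1)/(\tau_2-\tau_1)$ has boundary values $0$ and $1$. Its Dirichlet integral is at most $aN/(\tau_2-\tau_1)^2$. Both annuli therefore have modulus at least $(\tau_2-\tau_1)^2/(aN)$.

Gr\"otzsch's theorem \cite[Chapter II]{LV} says that a ring domain in the unit disc separating $0$ and $\zeta$ from the unit circle has modulus at most $\frac1{2\pi}\log(4/|\zeta|)$. Applying it in the coordinates $e^{2\pi(z-\beta)}$ and $e^{2\pi(\alpha-z)}$, we obtain for large $N$
\[
d:=\min(-\alpha,\beta)\ge\frac{(\tau_2-\tau_1)^2}{aN}-1\ge\frac{N\varepsilon^2}{2a}.
\]

\emph{Step 4.} Now \eqref{energy} gives $|v|\le a/\varepsilon$. Write $g'=\sum_{k\ne0}c_ke^{2\pi kz}$. Integrating over the two end segments of length one, \eqref{energy} also gives $|c_k|\le\sqrt{aN}\,e^{-2\pi|k|(d-1)}$. Hence
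\[
|g'|\le3\sqrt{aN}\,e^{-2\pi(d-3)}\qquad\text{on }\{|\Re z|\le2\}.
\]
The right-hand side tends to zero as $N\to\infty$, and (b) follows.
\end{proof}

\section{Proof of Theorem \ref{C}}

We allow an arbitrary admissible form $\omega'$, as this is needed in Section \ref{last}. Let $J$ be adapted to $L$. By Proposition \ref{tube}(a), the inner tube misses all reducible $J$-fibers.

Let $S\subset U$ be a two-chain bounded by a loop in $L$. The winding number of the loop under $\pr_j$ around $\zeta\in\{0\}\cup Z_j(J)$ is the intersection number of $S$ with the fiber over a nearby regular value. It therefore equals the intersection number with the reducible fiber over $\zeta$. Denote this winding class by $w_{j,\zeta}\in H^1(L;\Z)$. By (Y3), the class $w_j:=w_{j,0}$ is linking with $C_j(J)$, and
\begin{equation}\label{sum}
w_{j-1}+w_{j+1}=\sum_{\zeta\in Z_j(J)}w_{j,\zeta}.
\end{equation}

\begin{lemma}\label{annulus}
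The classes $w_j,w_{j+1}$ form a basis of $H^1(L;\Z)$. The set $\pr_j(L)$ lies in an embedded annulus in $\C^*\setminus Z_j(J)$ that surrounds the origin.
\end{lemma}
\begin{proof}
Let $\Sigma$ and $\Sigma'$ be fibers of $\pr_j$ and $\pr_{j+1}$ through points $P,P'\in L$. Let $(v,\gamma)$ and $(v',\gamma')$ be given by Proposition \ref{tube}(b).

Since $F_j\cdot F_{j+1}=1$, the map $\pr_{j+1}|_\Sigma$ is a homeomorphism onto $\PP^1$. It sends the two points of $\Sigma\cap D$ to $0$ and $\infty$. Therefore $w_j(v)=0$ and $w_{j+1}(v)=\pm1$. In the same way $w_j(v')=\pm1$ and $w_{j+1}(v')=0$. So $(w_j,w_{j+1})$ and $(v,v')$ are both bases.

The linear map $(z,z')\mapsto vz-v'z'$ has determinant $\pm1$, so its inverse has norm at most $\sqrt2\,a/\varepsilon$. The equation $P+vz=P'+v'z'$ has a purely imaginary solution. The equation $\gamma(z)=\gamma'(z')$ differs from it by a term of size at most $\varepsilon/(2a)$. By Brouwer's fixed point theorem it has a solution with $|\Re z|,|\Re z'|\le1$.

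Now fix $P'$ and let $P$ vary. We find that $\pr_j(L)\subset\pr_j(\operatorname{im}\gamma')$. The latter set is an embedded annulus surrounding $0$, because $\pr_j|_{\Sigma'}$ is a homeomorphism. It misses $Z_j(J)$, because $\gamma'$ lies in the inner tube.
\end{proof}

By the lemma, $w_{j,\zeta}=w_j$ if $\zeta$ lies inside the annulus, and $w_{j,\zeta}=0$ if it lies outside. The group $G$ fixes $w_j$ and permutes the classes $w_{j,\zeta}$, $\zeta\in Z_j(J)$, transitively. So these classes are all equal, and \eqref{sum} becomes $w_{j-1}+w_{j+1}=m_jw_j$ with $m_j\in\{0,b_j\}$. We record that
\begin{equation}\label{out}
m_j=0\quad\Longrightarrow\quad Z_j(J)\text{ lies in the unbounded component of }\C\setminus\pr_j(L).
\end{equation}

Next consider a smooth path of pairs $(\omega',L)$, with adapted structures given at its ends. Increase $N$ at both ends and extend the two tubes to a family of smaller width. This joins the given structures by a path of adapted ones. Along it the curves $C_j(J)$ move continuously and miss $L$. Hence the type is independent of $J$ and constant along paths of pairs.

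It remains to find two consecutive zeros. The recursion shows that $\det(w_j,w_{j+1})$ is independent of $j$, and we choose the orientation for which it equals $1$. The closed sequence $(w_j)$ then winds $k\ge1$ times around the origin, and
\[
\sum_jm_j=3n-12k
\]
by the ``twelve'' formula for such sequences \cite{PRV,HM}. For $b=1,2,3$ we have $n=5,6,8$ and $\sum b_j=5,9,16$. Either $b=3$, $k=2$ and all $m_j$ vanish, in which case we are done, or
\[
k=1\qquad\text{and}\qquad\sum_j(b_j-m_j)=b+1 .
\]
In the second case at least two entries vanish, say $m_0$ and $m_i$. Then $w_{n-1}=-w_1$. Since $k=1$, the vectors $w_2,\dots,w_{n-2}$ lie in an open half-plane bounded by $\R w_1$. If $2\le i\le n-2$, the relation $w_{i+1}=-w_{i-1}$ would force $i-1=1$ and $i+1=n-1$, that is, $n=4$. Hence $i=\pm1$. \qed

\section{Proof of Theorem \ref{D}}\label{last}

Fix $j$. Throughout this section $k$ runs over $\{j,j+1\}$.

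\subsection{Inflation}
For $R>1$, let $\sigma^0$ and $\sigma^\infty$ be rotation-invariant non-negative two-forms on $\C$ of total area one, supported in $\{r/2\le|x|\le r\}$ and $\{R\le|x|\le2R\}$ respectively. We take $\sigma^0$ positive in the interior of its annulus. Write $\sigma^\infty=dd^c\psi$, where $\psi$ is a non-decreasing function of $|x|$ that vanishes for $|x|\le R$. For $K\ge0$ put
\[
\omega^K=\omega+K\sum_kx_k^*\sigma^\infty .
\]
On $U$ this admissible form has the potential $\varphi^K=\varphi+K\sum_k\psi(x_k)$.

\begin{lemma}\label{back}
Let $c$ be large, let $R$ be large depending on $c$, and let $K\ge0$. Then $\varphi^K=\varphi$ on $\{\varphi\le c\}$. Every invariant exact torus of $(U,\omega^K)$ is isotopic to one in $\{\varphi<c\}$. Two such tori in $\{\varphi<c\}$ that are isotopic for $\omega^K$ are isotopic for $\omega$.
\end{lemma}
\begin{proof}
Near a point of $D$, choose coordinates in which $D$ is a union of coordinate axes. Let $E$ be minus the sum of the radial vector fields in the coordinates defining $D$. On a small neighborhood we have $E\varphi>0$ off $D$. Also, $x_k$ is either bounded there or satisfies $E|x_k|>0$ off $D$.

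Cover $D$ by finitely many such neighborhoods, and take $c$ so large that they contain $\{\varphi\ge c\}$. Let $R$ exceed the bounds just mentioned, as well as the maximum of $|x_k|$ on $\{\varphi\le c\}$. Then $\varphi^K$ has no critical point in $\{\varphi^K\ge c\}=\{\varphi\ge c\}$. Its downward gradient flow is the backward Liouville flow. This flow preserves $\{\varphi<c\}$ and eventually moves every compact set into it. Apply it to the given torus or isotopy.
\end{proof}

\subsection{Moving a torus into a bidisc}
Let $L^+$ and $L^-$ be invariant exact tori in $(U,\omega)$, both with $m_j=m_{j+1}=0$. Choose a smooth path $J_t\in\mathcal J(\omega)$, $t\in[-1,1]$, that equals $J_0$ at $t=0$ and is constant and adapted to $L^\pm$ near $t=\pm1$. Let $\pr_{k,t}$ be the corresponding maps.

Take $c$ and $R$ as in Lemma \ref{back}, with $L^\pm\subset\{\varphi<c\}$. Increase $R$ so that all $J_t$ equal $J_0$ on $\{|x_k|\ge R\}$. This set is then the preimage of $\{|x|\ge R\}$ under $\pr_{k,t}$, and $\pr_{k,t}=x_k$ on it.

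We claim that there are equivariant diffeomorphisms $\theta_{k,t}$ of $\PP^1$, smooth in $t$, fixing $0$ and supported in $\{|x|<R\}$, with $\theta_{k,0}=\mathrm{id}$, such that the maps $f_{k,t}=\theta_{k,t}\circ\pr_{k,t}$ have the following properties.
\begin{enumerate}
\item[(F1)] The reducible fibers of $f_{k,t}$ lie over $0$, $\infty$ and the roots of $1+x^{b_k}$.
\item[(F2)] We have $|f_{k,\pm1}|<r/2$ on $L^\pm$.
\end{enumerate}
Property (F1) is achieved by equivariant isotopy extension. For (F2), let $H$ be the union of $\pr_{k,\pm1}(L^\pm)$ with the bounded components of its complement. It is an invariant continuum containing $0$, and by \eqref{out} it misses $Z_k(J_{\pm1})$. A level curve of the Riemann map of $\PP^1\setminus H$ bounds an invariant disc around $H$ that lies in $\{|x|<R\}\setminus Z_k(J_{\pm1})$. In a Riemann coordinate on this disc centered at $0$, the group acts by rotations. A radial isotopy supported in the disc shrinks $H$ into any prescribed neighborhood of $0$. Performing it while $J_t$ is constant proves the claim.

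For $s\in[0,1]$ define
\[
\omega_{t,s}=\omega+K\sum_kf_{k,t}^*\bigl((1-s)\sigma^\infty+s\sigma^0\bigr).
\]
By (F1) these forms are smooth. They are invariant and tame $J_t$, and $\omega_{t,0}=\omega^K$.

Choose an invariant one-form $\beta_k$ on $\PP^1$ with $d\beta_k=\sigma^0-\sigma^\infty$ that vanishes on $\{|x|\le r/2\}$, near $\infty$, and near the roots of $1+x^{b_k}$. To find it, take the rotation-invariant primitive and subtract an exact form supported near the roots. At the nodes each $f_{k,t}$ equals $0$ or $\infty$. So $K\sum f_{k,t}^*\beta_k$ is a primitive of $\partial_s\omega_{t,s}$ that vanishes near the nodes. Moser's argument and Lemma \ref{tangent} now give a smooth family of equivariant diffeomorphisms $\Psi_{t,s}$ of $Y$ with
\begin{equation}\label{moser}
\Psi_{t,0}=\mathrm{id},\qquad\Psi_{t,s}(D)=D,\qquad\Psi_{t,s}^*\omega_{t,s}=\omega^K .
\end{equation}
On $U$ the form $\omega_{t,s}$ has the primitive $d^c\varphi^K+sK\sum f_{k,t}^*\beta_k$. For $t=\pm1$ it equals $\lambda$ near $L^\pm$, by (F2). Thus $L^\pm$ is an exact Lagrangian for every $\omega_{\pm1,s}$.

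\begin{lemma}\label{barrier}
For large $K$ there are smooth families of invariant exact tori $L_t^\pm\subset(U,\omega_{t,1})$, with $t$ between $0$ and $\pm1$, such that $L^\pm_{\pm1}=L^\pm$ and $L_0^\pm$ lies in the interior of $\Omega_j$.
\end{lemma}
\begin{proof}
Let $A=\{r/2\le|x|\le r\}$. We first choose an invariant vector field $V_t$, tangent to $D$ and vanishing near the nodes, such that
\[
\partial_tf_{k,t}+df_{k,t}(V_t)=0\qquad\text{on }f_{k,t}^{-1}(A),\quad k=j,j+1 .
\]
These conditions are affine, so it suffices to satisfy them locally. A point lying in both preimages is not on $D$, and the two fibers through it are transverse. At a point lying in only one preimage, $df_{k,t}$ is onto. If that point is on $D$, it lies on a section and is not a node, so $df_{k,t}$ is already onto on $TD$. Hence $V_t$ exists, and it does not depend on $K$.

By construction $(\partial_t+\mathcal L_{V_t})\omega_{t,1}=d\iota_{V_t}\omega$. Lemma \ref{tangent} provides $W_t$, tangent to $D$, with
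\begin{equation}\label{W}
\iota_{W_t}\omega_{t,1}=-\iota_{V_t}\omega+dh_t .
\end{equation}
The flow of $V_t+W_t$ is equivariant, preserves $D$, and intertwines the forms $\omega_{t,1}$. Let $L_t^\pm$ be the image of $L^\pm$ under this flow. It is exact because $U$ is simply connected.

The right-hand side of \eqref{W} is bounded independently of $K$. By Lemma \ref{tangent}, it suffices to check that the $\omega_{t,1}$-complement of $TD$ stays uniformly transverse to $TD$. At a point of $D$, at most one $f_{k,t}$ takes a value in $A$. If neither does, then $\omega_{t,1}=\omega$ there. Otherwise $TY=TD\oplus\ker df_{k,t}$. The complement then consists of the vectors $\xi+e$, with $\xi\in\ker df_{k,t}$ and $e\in TD$ determined by
\[
\omega_{t,1}(e,\cdot)|_{TD}=-\omega(\xi,\cdot)|_{TD}.
\]
Since $\omega_{t,1}\ge\omega$ on $TD$, the ratio $|e|/|\xi|$ is bounded independently of $K$.

Evaluating \eqref{W} on $J_tW_t$ now gives, with $C$ independent of $K$,
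\[
|W_t|^2+K\sum_k(f_{k,t}^*\sigma^0)(W_t,J_tW_t)\le C|W_t| ,
\]
where the norm is that of $\omega(\cdot,J_t\cdot)$. All terms on the left are non-negative, so each is at most $C^2$.

Let $B=\{2r/3\le|x|\le5r/6\}$. On $f_{k,t}^{-1}(B)$ the non-negative quadratic forms $(f_{k,t}^*\sigma^0)(\cdot,J_t\cdot)$ and $|df_{k,t}(\cdot)|^2$ have the same kernel. By compactness they are uniformly comparable. Along a flow line we therefore have
\[
\frac d{dt}f_{k,t}=df_{k,t}(W_t)=O(K^{-1/2})\qquad\text{while }f_{k,t}\in B .
\]
For large $K$, no flow line can cross $B$ in time one. By (F2), $|f_{k,t}|<r$ on $L_t^\pm$ for all $t$. Since $f_{k,0}=x_k$, the lemma follows.
\end{proof}

\subsection{End of the proof}
On $\Omega_j$ the form $\omega_{0,1}=\omega+K\sum x_k^*\sigma^0$ is a product of two rotation-invariant area forms, each of total area $M>K$. Let $\mu_k$ be the area coordinate and $\vartheta_k\in\R/\Z$ the angle of $x_k$. On $\Omega_j\setminus D$, our primitive of $\omega_{0,1}$ differs from $\sum(\mu_k-\nu_k)\,d\vartheta_k$ by an exact form. Take $K>\max\nu_k$. Then the interior of $\Omega_j\setminus D$ is identified with
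\[
T^2\times(-\nu_j,M-\nu_j)\times(-\nu_{j+1},M-\nu_{j+1})\subset T^*T^2,
\]
and the two notions of exactness agree. This set is fiberwise star-shaped. Its zero section $T$ is an invariant exact torus, and $G$ acts on it freely by translations.

\emph{Uniqueness.} Apply Theorem \ref{DGI} to $L_0^\pm/G\subset T^*(T^2/G)$ and lift the isotopies to $T^*T^2$. Fiberwise scaling confines them to the star-shaped set. So $L_0^-$ and $L_0^+$ are joined by a path $L'_\tau$ of invariant exact tori in $(U,\omega_{0,1})$. By \eqref{moser}, the paths
\[
s\mapsto\Psi_{\pm1,s}^{-1}(L^\pm),\qquad t\mapsto\Psi_{t,1}^{-1}(L_t^\pm),\qquad\tau\mapsto\Psi_{0,1}^{-1}(L'_\tau)
\]
consist of invariant exact tori in $(U,\omega^K)$. Together they join $L^-$ to $L^+$. By Lemma \ref{back}, the tori $L^-$ and $L^+$ are isotopic in $(U,\omega)$.

\emph{Existence.} The admissible forms $\omega_{0,s}$, the maps $\Psi_{0,s}$ and the torus $T$ can be defined without reference to $L^\pm$. Choose $J\in\mathcal J(\omega_{0,1})$ adapted to $T$ and equal to $J_0$ outside $\Omega_j$. The curves $C_i$ miss $\Omega_j$, so $C_i(J)=C_i$ for all $i$. Hence $w_i$ is the winding class of $x_i$ on $T$. By \eqref{rec}, $m_iw_i$ is the winding class of $1+x_i^{b_i}$. On $T$ we have $|x_j|,|x_{j+1}|<1$, and $|x_i|>1$ for all other $i$. So $m_j=m_{j+1}=0$, and $m_i=b_i$ for all other $i$.

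The pairs $(\omega_{0,s},\Psi_{0,s}\Psi_{0,1}^{-1}(T))$ join $(\omega_{0,1},T)$ to an exact torus for $\omega^K$. Move this torus into $\{\varphi<c\}$ by Lemma \ref{back}, and then decrease $K$ to zero. The result is an invariant exact torus in $(U,\omega)$, whose class is the $j$-th cluster torus. It has the same type as $T$, because the type is constant along paths of pairs. This proves Theorem \ref{D}, and with it Theorems \ref{A} and \ref{B}. \qed

\end{document}
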